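\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}
\usepackage[small,compact]{titlesec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\Round}{\textsc{Round}}

\title{Stackelberg Toll Location is Approximable within $n^{o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the Stackelberg shortest path game, a leader prices the links she owns and a client then takes a cheapest $s$-$t$ path. We study the game in which the leader must first buy her links under a budget. Up to a logarithmic factor this is shortest path interdiction, for which the published guarantee is linear in the size $n$ of the network.

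We give a randomized polynomial-time algorithm that exceeds the budget by a factor of at most $1+\eps$ and achieves ratio $2^{O(\sqrt{\log n})}\eps^{-O(1)}$ for both problems, on arbitrary directed graphs. We also consider a leader who acts over time, in the problem known as Resource Minimization for Fire Containment. For general graphs we improve its approximation ratio from $O(\sqrt n)$ to $2^{O(\sqrt{\log n})}$.

Both results come from one rounding theorem for a linear relaxation of difference constraints. The rounding violates few constraints and, at the same time, loses almost nothing in the total amount of violation.
\end{abstract}

\section{Introduction}\label{sec:intro}

A company wants to enter a network market, but it owns nothing yet. Some links are for sale, and the company has a budget. It may put a toll on every link it buys. A client will then travel from $s$ to $t$ along a cheapest route. The company thus has two decisions to make: which links to buy, and how to price them. The second decision has been studied for almost thirty years. This paper is about the first.

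We call the problem \emph{Stackelberg Toll Location} ({\sc TollLoc}). The input is a directed graph $G=(V,E)$ with vertices $s$ and $t$, an integer length $\ell_e\ge0$ and a cost $c_e\in[0,\infty]$ for each arc, and a finite budget $B$. The leader buys a set $F\subseteq E$ with $c(F)\le B$ and puts nonnegative tolls on its arcs. The client takes an $s$-$t$ path that minimizes length plus tolls, breaking ties in the leader's favor. The leader wants to maximize the tolls paid. Throughout, $n=|V|+|E|$ and logarithms are to base $2$.

When every cost is $0$ or $\infty$, this is the Stackelberg shortest path game ({\sc StackSP}) of Labb\'e, Marcotte and Savard~\cite{LMS}. That game has an $O(\log n)$-approximation~\cite{RSM,BHK}. Chalermsook, Laekhanukit and Nanongkai~\cite{CLN}, and independently Briest and Khanna~\cite{BK}, showed that it is NP-hard to approximate within $2-\eps$. The authors of~\cite{CLN} point out that linear programming had been of little use on such games, and they hope for techniques that reach a wider class of bilevel programs.

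Once the leader has to choose her links, much less is known. The best revenue from a set $F$ equals $\dist_{G-F}(s,t)-\dist_G(s,t)$ up to a logarithmic factor. Choosing $F$ is therefore essentially \emph{Shortest Path Interdiction}: delete arcs of cost at most $B$ so as to maximize the $s$-$t$ distance. An $O(n)$-approximation is easy, by finding the largest $L$ such that the subgraph of arcs shorter than $L$ has an $s$-$t$ cut of cost at most $B$. We know of no published polynomial-time algorithm with a subpolynomial ratio, even one that exceeds the budget by a constant factor. The usual path relaxation has a polynomial integrality gap~\cite{Baier}.

\paragraph{Our results and techniques}
We show that a stronger linear program does work. All our algorithms are randomized, run in polynomial time, and succeed with high probability.

\begin{theorem}\label{thm:main}
For every $\eps\in[1/n,1]$, there is an algorithm for {\sc TollLoc} that spends at most $(1+\eps)B$ and collects revenue at least $\opt/\Lambda$, where
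\[\Lambda=2^{O(\sqrt{\log n})}\,\eps^{-O(1)}\]
and $\opt$ is the best revenue with budget $B$. The same holds for Shortest Path Interdiction. With budget $2^{O(\sqrt{\log n})}B$, one can instead reach revenue $\opt/O(\log n)$, or distance $\opt/4$.
\end{theorem}

If the leader may take any $k$ arcs, the choice $\eps=1/(k+1)$ respects the budget exactly. So the classical problem of the $k$ most vital arcs has a $k^{O(1)}2^{O(\sqrt{\log n})}$-approximation, in time polynomial in both $n$ and $k$.

Our second result concerns a leader whose budget arrives over time. In \emph{Resource Minimization for Fire Containment} ({\sc RMFC}), a fire starts at $s$ on day $0$. On each later day the leader protects up to $B$ vertices that are not burning, and then the fire spreads to all unprotected out-neighbors of burning vertices. We want the least $B$ with which no vertex of a given set $S$ ever burns. The best published ratio for general graphs that we know of is $O(\sqrt n)$~\cite{ACHS}.

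\begin{theorem}\label{thm:fire}
{\sc RMFC} has a $2^{O(\sqrt{\log n})}$-approximation on arbitrary directed or undirected graphs.
\end{theorem}

In both games the follower's behavior is described by a potential on the vertices, and the leader pays for the arcs on which the potential jumps. This leads to a common abstraction. In \emph{Difference Constraint Deletion} ({\sc DiffDel}), each arc $e=(u,v)$ has a cost $c_e\in[0,\infty]$ and an integer length $\ell_e$ of either sign, and it stands for the constraint $x(v)-x(u)\le\ell_e$. We want a cheapest set of arcs whose removal makes the system feasible, that is, leaves no negative cycle.

\begin{theorem}\label{thm:diff}
{\sc DiffDel} has a $2^{O(\sqrt{\log n})}\log(2W)$-approximation, where $W\ge1$ is such that all lengths are at least $-W$.
\end{theorem}

Our relaxation describes a random potential through its distributions on triples of vertices. The mean of this potential violates many constraints, each by a little. We must concentrate these violations on few arcs without ever violating an undeletable one. The key insight is that the mean can be written locally as a convex combination of two simpler functions. The \emph{head} responds only to small fluctuations of the potential. The \emph{tail} responds to large ones, but has small weight. We round both recursively and replace the convex combination by a random staircase that follows the tail only rarely. Each level of the recursion loses a constant factor in the number of violations, and almost nothing in their total size. The second property is what keeps the budget within $1+\eps$.

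Three things are not achieved here. We do not improve the ratio for {\sc StackSP} itself. We do not remove the factor $1+\eps$ from the budget in general. And our ratios, while subpolynomial, are not polylogarithmic.

\subsubsection*{Related work}
Joint design and pricing of a network was formulated as a bilevel program by Brotcorne et al.~\cite{BLMS}. Shortest Path Interdiction is NP-hard to approximate within any factor below $2$~\cite{Khachiyan}. Lee~\cite{Lee} showed, from the Unique Games Conjecture, that no constant ratio is possible even with a constant-factor violation of the budget. If arcs can be lengthened continuously at linear cost, the problem reduces to minimum cost flow~\cite{FH}. For the converse problem, Length-Bounded Cut, Baier et al.~\cite{Baier} give an $O(n^{2/3})$-approximation, with $n$ counting vertices only.

Chalermsook and Chuzhoy~\cite{CC} and Anshelevich et al.~\cite{ACHS} give logarithmic approximations for {\sc RMFC} on directed layered graphs, and a constant ratio is known on trees~\cite{ABZ}. Lee~\cite{Lee} rules out a constant ratio on general graphs under a variant of the Unique Games Conjecture.

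The parameterized complexity of {\sc DiffDel} is studied in~\cite{Berczi}. When all lengths are $-1$ it is the feedback arc set problem, which has a polylogarithmic approximation~\cite{Seymour,ENSS}. Other special cases are Length-Bounded Cut, the discrete time-cost tradeoff problem~\cite{DHV}, and the single-commodity minimum toll booth problem~\cite{HR,BLN}; see Appendix~\ref{app:special}. It matters that there is only one potential. With many clients, Length-Bounded Cut contains directed multicut, which is hard to approximate within $2^{\Omega(\log^{1-\eps}n)}$ unless $\mathsf{NP}\subseteq\mathsf{ZPP}$~\cite{CK}.

We borrow several tools. The relaxation is of Sherali--Adams type~\cite{SA}. The head and the tail are truncated forms of the Rockafellar--Uryasev formula for conditional value-at-risk~\cite{RU}. Local solutions are glued with random shifts as in~\cite{LS,MPX}. Long arcs are handled by scaling~\cite{Goldberg}, and tolls are set by the single-price method~\cite{BHK}.

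\paragraph{Organization}
Section~\ref{sec:relax} presents the relaxation and states the rounding theorem. Section~\ref{sec:alg} describes the rounding algorithm, and Section~\ref{sec:intuition} explains the ideas behind it. Section~\ref{sec:analysis} derives the three theorems above and then proves the rounding theorem.

\section{The Relaxation}\label{sec:relax}

Fix a directed graph whose integer lengths satisfy $\ell_e\ge-1$, and an integer $N\ge n\ge2$. For a function $f$ on vertices and an arc $e=(u,v)$, write $\Delta_ef=f(v)-f(u)$.

A \emph{local solution} gives, for each set of at most three vertices, a probability distribution on assignments of values in $\{0,\dots,N-1\}$ to that set. The distributions must agree on common subsets. We write $X_v$ for the value of $v$, so the expectation of any function of at most three of the $X_v$ is well defined. The local solutions form a polytope with a description of size polynomial in $N$. Every potential with values in $\{0,\dots,N-1\}$ is a point of it, and $\Pr[X_v-X_u>\ell_e]$ is a linear function on it.

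The \emph{excess} of a function $x$ on an arc $e$ is
\[\exc_x(e)=\max\{0,\ \Delta_ex-\ell_e-N^{-2}\}.\]
The tolerance $N^{-2}$ is harmless because lengths are integers.

\begin{theorem}[Rounding]\label{thm:round}
Suppose we are given a local solution, a number $\eps\in[1/N,1]$, and for each arc $e=(u,v)$ a number $p_e\ge\Pr[X_v-X_u>\ell_e]$ that is either $0$ or at least $N^{-2}$. In expected polynomial time we can sample $x:V\to\mathbb Q$ with the following properties, where $\kappa=2^{O(\sqrt{\log N})}\eps^{-O(1)}$.
\begin{enumerate}
\item[R1.] $|x(v)-\E X_v|\le\eps N$ for every vertex $v$.
\item[R2.] $\Pr[\exc_x(e)>0]\le\kappa\,p_e$ for every arc $e$.
\item[R3.] $\E\exc_x(e)\le(1+\eps)N\,p_e$ for every arc $e$.
\end{enumerate}
\end{theorem}

From here until Section~\ref{sec:analysis}, and again in Section~\ref{sec:proof}, the input of this theorem is fixed. For $\delta\in(0,\infty]$, let $[y]_\delta=\min\{\max\{y,0\},\delta\}$ and $\bar\delta=\min\{\delta,N\}$. Given $U\subseteq V$ and $f:U\to\mathbb R$, define
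\[g^\delta_{uv}(a)=\E\big[(X_v-f(v))-(X_u-f(u))-a\big]_\delta\qquad(u,v\in U,\ a\in\mathbb R).\]
This is nonincreasing in $a$ and nondecreasing in $\delta$. Since $[y+y']_\delta\le[y]_\delta+[y']_\delta$, the distribution on $\{z,u,v\}$ gives
\begin{equation}\label{eq:tri}
g^\delta_{zv}(a+b)\le g^\delta_{zu}(a)+g^\delta_{uv}(b).
\end{equation}

\begin{definition}
The function $f$ is \emph{$(\delta,\tau,r)$-smooth} on $U$ if
\[a+g^\delta_{uv}(a)/\tau\ge0\qquad\text{for all }u,v\in U\text{ and }-r\le a\le0.\]
\end{definition}

The mean $f(v)=\E X_v$ is $(\infty,1,r)$-smooth for every $r$, because $\E[Y]_\infty\ge\E Y$ for any random variable $Y$. Smoothness limits how much $f$ can violate an arc.

\begin{lemma}\label{lem:arc}
Let $f$ be $(\delta,\tau,r)$-smooth on $U$, let $e=(u,v)$ have both ends in $U$, and let $q=\bar\delta p_e/\tau$. If $q<r$, then $\Delta_ef-\ell_e\le q$.
\end{lemma}
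\begin{proof}
Let $a=\ell_e-\Delta_ef$, and assume $a<0$. Since $X_v-X_u-\ell_e\le N$,
\begin{equation}\label{eq:arc}
g^\delta_{uv}(a)=\E[X_v-X_u-\ell_e]_\delta\le\bar\delta p_e.
\end{equation}
Smoothness at $\max\{a,-r\}$ gives $\min\{|a|,r\}\le q$. As $q<r$, we get $|a|\le q$.
\end{proof}

Note that \eqref{eq:arc} holds whatever the sign of $a$.

\section{The Algorithm}\label{sec:alg}

\paragraph{Overview}
The algorithm is a recursive procedure \Round. It receives a smooth function $f$ and a precision $\eta$, and returns a random function within $\eta$ of $f$. It first covers its domain by clusters and splits $f$ on each cluster into a head and a tail (Section~\ref{sec:split}). It then rounds the two parts and reassembles the results (Section~\ref{sec:procedure}). The following parameters are the same in all calls:
\begin{gather*}
h=\ceil{5\sqrt{\log N}}+2,\qquad \sigma=\frac1{\ceil{12h/\eps}},\qquad k_0=\ceil{\tfrac2\sigma\ln\tfrac N\sigma},\qquad P=10k_0,\\
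M=\max\Big\{2P,\ \ceil{2^{\sqrt{\log N}}}\Big\},\qquad\lambda=\frac1M,\qquad R=\frac{24M}{\sigma^3}.
\end{gather*}
In particular $\sigma\le1/24$, $M\ge2/\sigma$, and $e^{6\sigma h}\le e^{\eps/2}\le1+\eps\le2$.

\subsection{Splitting a smooth function}\label{sec:split}

Let $f$ be $(\delta,\tau,r)$-smooth on $U$, with $2r\le\delta$. Put
\[\tau_H=\frac{(1-\lambda)\tau}{1+\sigma},\qquad\tau_T=\frac{\lambda\tau}{1+\sigma}.\]
For a \emph{pivot} $z\in U$ and a vertex $v\in U$, define the head, the tail and the \emph{cone} by
\begin{gather*}
H_z(v)=\min_{|a|\le r}\Big\{a+\frac{g^{2r}_{zv}(a)}{\tau_H}\Big\},\qquad
T_z(v)=\min_{|a|\le r}\Big\{a+\frac{g^{\delta}_{zv}(a)}{\tau_T}\Big\},\\
C_z(v)=(1-\lambda)H_z(v)+\lambda T_z(v).
\end{gather*}
We measure distance from the pivot by
\[D(z,v)=\min_{a\ge0}\big\{a+g^\delta_{zv}(a)/\tau\big\}.\]
By \eqref{eq:tri}, $D$ satisfies the triangle inequality. It need not be symmetric. The next lemma, proved in Section~\ref{sec:proof}, is the heart of the algorithm.

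\begin{lemma}[Splitting]\label{lem:split}
Let $0\le\gamma\le\sigma^2r/(6M)$ and $U_z=\{v\in U:D(z,v)\le\gamma\}$.
\begin{enumerate}
\item[(a)] $C_z(z)\le0$, and $C_z(v)\ge\sigma D(z,v)$ for all $v\in U$.
\item[(b)] On $U_z$, the function $f+H_z$ is $(2r,\tau_H,(1-\sigma)r)$-smooth, and the function $f+T_z$ is $(\delta,\tau_T,(1-\sigma)r)$-smooth.
\end{enumerate}
\end{lemma}

\subsection{The procedure}\label{sec:procedure}

In a call with precision $\eta$, let $w=\eta/P$. Let $\psi:\mathbb R\to\mathbb R$ be the continuous \emph{staircase} with $\psi(0)=0$ that has slope $1$ on the intervals $[jMw,\,jMw+w]$ for $j\in\mathbb Z$, and slope $0$ elsewhere. Then
\begin{equation}\label{eq:psi}
0\le\psi(y)-\lambda y\le w\qquad\text{for all }y.
\end{equation}
The call $\Round(U,f,\delta,\tau,r,\eta)$ does the following, with all random choices independent.

\begin{enumerate}
\item \textbf{Stop.} If $\eta\le N^{-2}$ or $\tau\le N^{-2}$, return $f$.

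\item \textbf{Cluster.} For each $z\in U$, draw an integer $G_z\ge0$ with $\Pr[G_z\ge k]=(1+\sigma)^{-k}$, and set $\rho_z=5w\min\{G_z,k_0\}$. Let
\[\mu(v)=\min_{z\in U}\,\big(C_z(v)-\rho_z\big),\qquad W_z=\{v\in U:\ C_z(v)-\rho_z\le\mu(v)+5w\}.\]

\item \textbf{Recurse.} For each nonempty $W_z$, make a \emph{head call} and a \emph{tail call}:
\begin{align*}
x^H_z&=\Round(W_z,\ f+H_z,\ 2r,\ \tau_H,\ 2R\eta/M,\ \eta/M),\\
x^T_z&=\Round(W_z,\ f+T_z,\ \delta,\ \tau_T,\ (1-\sigma)r,\ \eta).
\end{align*}

\item \textbf{Combine.} Draw $k_z$ uniformly from $\{0,\dots,M-1\}$. On $W_z$, let
\[x_z=x^H_z+\psi\big(x^T_z-x^H_z+k_zw\big)-\lambda k_zw.\]

\item \textbf{Glue.} Return $x(v)=\min\{x_z(v)-\rho_z:\ v\in W_z\}$.
\end{enumerate}

The initial call is $\Round(V,\E X,\infty,1,2R\eta_0,\eta_0)$ with $\eta_0=N/(4RM)$.

\section{Intuition and Overview of the Analysis}\label{sec:intuition}

\paragraph{What the relaxation knows}
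Consider a chain of $2L$ stages. Each stage consists of a deletable arc of length $0$ in parallel with an undeletable arc of length $1$. To raise the distance to $L$ we must delete $L$ arcs. The path relaxation pays only $2$, since it may put weight $1/L$ on every deletable arc. A local solution cannot do this. In each stage the potential rises by at most $1$, and it rises at all only with probability $p_e$. So its mean rises by at most $p_e$, and $\sum_ep_e\ge L$. The useful information is this \emph{product} of a bound on size and a bound on probability. Smoothness keeps track of the two factors separately, through $\delta$ and $\tau$.

\paragraph{Two easy cases}
By Lemma~\ref{lem:arc}, a smooth function violates $e$ by at most $\delta p_e/\tau$. We aim to violate $e$ with probability roughly $p_e/\tau$. If $\delta$ is tiny, the violation is absorbed by the tolerance. If $\tau$ is tiny, then $p_e/\tau\ge1$ for every deletable arc, and there is nothing to prove. The recursion moves towards these two cases. A head call divides $\delta$ by about $M$, and a tail call divides $\tau$ by about $M$.

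\paragraph{Why the split is possible}
Near a pivot $z$, the difference $X_v-X_z$ is usually concentrated in a short interval, and it leaves that interval only rarely. The head accounts for the first kind of behavior and the tail for the second. Since the second kind is rare, the tail needs only weight $1/M$. The cone is made slightly too steep, by a factor $1+\sigma$. As a result a pivot can be competitive at $v$ only if it is near $v$, which is where the split is valid.

\paragraph{The role of the staircase}
The rounded tail violates $e$ about $M$ times too often. In the convex combination of head and tail, these violations would be small, but they would all be present. The staircase has the same average slope as the convex combination, yet it ignores the tail except on a $1/M$ fraction of its range. This cancels the factor $M$. The staircase and the final minimum are both monotone and commute with adding a constant. Hence they never violate an arc that all of their arguments satisfy.

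\paragraph{Getting $2^{O(\sqrt{\log n})}$}
Each level multiplies the probability of a violation by a constant, since both the head and the tail may cause one. There are $O(\log N/\log M)$ levels, and the limited precision costs a further factor polynomial in $M$. The two losses balance at $\log M=\sqrt{\log N}$. The \emph{amount} of violation behaves better. The head contributes only a $\sigma$ fraction of it, so each level loses only $1+O(\sigma)$. For Theorem~\ref{thm:main} we keep a thin random window of the rounded potential. An arc is then deleted with probability governed by the amount of its violation, up to a term that shrinks with the window.

\section{Analysis}\label{sec:analysis}

We first derive the theorems of Section~\ref{sec:intro} from Theorem~\ref{thm:round}, which is then proved in Section~\ref{sec:proof}. Expected running time is turned into worst-case running time by timing out and repeating.

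\subsection{Difference constraints}

\begin{proof}[Proof of Theorem~\ref{thm:diff}]
Assume the optimum is finite. Suppose first that all lengths are at least $-1$, and take $N=n$. A feasible subsystem then has a solution with values in $\{0,\dots,N-1\}$, given by shifted shortest path distances.

Guess the largest cost $c^*$ in an optimal solution. Find a local solution that minimizes $\sum_ec_ep_e$, where $p_e=\Pr[X_v-X_u>\ell_e]$, subject to $p_e=0$ whenever $c_e>c^*$. Its value is at most $\opt$. Raise every other $p_e$ to at least $N^{-2}$, which adds at most $c^*\le\opt$. Apply Theorem~\ref{thm:round} with $\eps=1$, and delete the arcs of positive excess. By R2 the expected cost is at most $2\kappa\,\opt$. Every remaining simple cycle has length at least $-n/N^2>-1$, so its length is nonnegative. By repetition we get cost at most $4\kappa\,\opt$ with high probability.

For general lengths, let $\ell^{(k)}_e=\ceil{\ell_e/2^k}$. For $k=\ceil{\log(2W)}$ these are all nonnegative. Suppose that the arcs not yet deleted have an integer solution $x$ with respect to $\ell^{(k+1)}$. On these arcs,
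\[\ell^{(k)}_e-2\Delta_ex\ \ge\ 2\ell^{(k+1)}_e-1-2\Delta_ex\ \ge\ -1 .\]
The lengths on the left have the same cycle sums as $\ell^{(k)}$. Their optimum is at most $\opt$, because $\ell^{(k)}\ge\ell/2^k$. So the first part makes the system feasible for $\ell^{(k)}$ at an additional cost of $4\kappa\,\opt$. After $\ceil{\log(2W)}$ rounds we reach $k=0$.
\end{proof}

\subsection{Toll location and interdiction}

The link between the two problems is the following known fact~\cite{RSM,BHK}. A short proof is in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:price}
Let $\Gamma(F)=\dist_{G-F}(s,t)-\dist_G(s,t)$. No tolls on $F$ collect more than $\Gamma(F)$. If $\Gamma(F)$ is finite, one can find in polynomial time tolls on $F$ that collect at least $\Gamma(F)/(1+\ln n)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If some $s$-$t$ cut costs at most $B$, buying it gives unbounded revenue and infinite distance. Assume otherwise. For {\sc TollLoc}, remove the vertices that $s$ cannot reach, and replace the length of $e=(u,v)$ by $\ell_e+\dist_G(s,u)-\dist_G(s,v)\ge0$. Then $\Gamma(F)$ is the $s$-$t$ distance in $G-F$. By Lemma~\ref{lem:price}, it is enough to treat interdiction.

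We prove the bound with $(1+O(\eps))B$ for $\eps\le1/10$, and then divide $\eps$ by a constant. Assume $\opt>0$, and guess a power of two $L$ with $L\le\opt<2L$. Take $N=n^C$, where the absolute constant $C$ is so large that
\[\omega:=\eps N/\kappa\ge2 .\]
Replace each length by $\ell'_e=\lfloor2N\ell_e/L\rfloor$. A path of length at least $L$ has new length at least $2N-n\ge N$. Conversely, $\ell\ge L\ell'/(2N)$.

Let $F^*$ be an optimal set. The potential $\min\{N-1,\dist'_{G-F^*}(s,v)\}$, where $\dist'$ uses $\ell'$, is $0$ at $s$ and $N-1$ at $t$, and it violates only arcs of $F^*$. So linear programming finds a local solution with
\[X_s=0,\qquad X_t=N-1,\qquad\sum_ec_ep_e\le B,\qquad p_e=0\text{ whenever }c_e>B.\]
After raising the other $p_e$ to at least $N^{-2}$, we have $\sum_ec_ep_e\le(1+\eps)B$. Let $x$ be given by Theorem~\ref{thm:round}.

Choose $\theta$ uniformly from $[\eps N,(1-3\eps)N]$, and let $y(v)$ be the point of $[\theta,\theta+\omega]$ nearest to $x(v)$. Delete the set
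\[F=\{e:\ \Delta_ey>\ell'_e+N^{-2}\}.\]

\emph{Distance.} By R1, $x(s)\le\eps N\le\theta$ and $x(t)\ge(1-2\eps)N\ge\theta+\omega$. Hence $y(t)-y(s)=\omega$. Every $s$-$t$ path in $G-F$ has new length at least $\omega-n/N^2\ge\omega/2$. Its original length is at least $\eps L/(4\kappa)\ge\eps\,\opt/(8\kappa)$.

\emph{Cost.} Since $\ell'_e\ge0$, an arc $e=(u,v)$ can be in $F$ only if $\exc_x(e)>0$ and
\[x(u)-\omega<\theta<x(v)-\ell'_e-N^{-2}.\]
This interval has length $\exc_x(e)+\omega$. By R2 and R3,
\[\Pr[e\in F]\le\frac{\E\exc_x(e)+\omega\Pr[\exc_x(e)>0]}{(1-4\eps)N}\le\frac{1+2\eps}{1-4\eps}\,p_e .\]
So $\E\,c(F)\le(1+O(\eps))B$. For a given $x$, we can find the best $\theta$ by trying polynomially many values. By Markov's inequality, a trial costs $(1+O(\eps))B$ with probability $\Omega(\eps)$. We run polynomially many trials for each $L$, and return the best set among those that meet the cost bound.

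For the last statement of the theorem, use the lengths $\ell'$ with $N=n$, and add an undeletable arc $(t,s)$ of length $-N$. Deleting $F^*$ leaves no negative cycle. Theorem~\ref{thm:diff} finds a set of cost $2^{O(\sqrt{\log n})}B$ with the same property. After deleting it, the distance is at least $L/2\ge\opt/4$.
\end{proof}

\subsection{Fire containment}

\begin{proof}[Proof of Theorem~\ref{thm:fire}]
Replace undirected edges by pairs of opposite arcs. Let $B$ be the optimum, and let $K\ge2$ be the least integer with $2^K>nK$. We build one instance of {\sc DiffDel} that looks at the fire on all time scales $2^k$, for $1\le k\le K$.

For each scale $k$ and each $v\ne s$ there are two variables, $y_k(v)$ and $x_k(v)$. All the symbols $x_k(s)$ denote a single further variable, which we normalize to $0$. The undeletable constraints are
\begin{align*}
y_k(v)-x_k(u)&\le2^{K-k}&&\text{for each arc $(u,v)$ with $v\ne s$},\\
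x_{k+1}(v)-x_k(v)&\le0&&\text{for each $v\neq s$ and $k<K$},\\
x_K(s)-x_K(v)&\le-2^K&&\text{for each $v\in S$}.
\end{align*}
The deletable constraints are $x_k(v)-y_k(v)\le0$, at cost $2^{-k}$ each.

Take an optimal strategy. Let $b(v)$ be the day on which $v$ burns, or $\infty$ if it never does, and let $a(v)$ be the least value of $b(u)+1$ over arcs $(u,v)$. Put
\[x_k(v)=\min\{2^{K-k}b(v),2^K\},\qquad y_k(v)=\min\{2^{K-k}a(v),2^K\}.\]
These values satisfy the undeletable constraints. If $x_k(v)>y_k(v)$, then $v$ was protected during the first $2^k$ days, which holds for at most $2^kB$ vertices. So the instance has optimum at most $KB$. Theorem~\ref{thm:diff} gives a solution of cost at most $\kappa'KB$, with $\kappa'=2^{O(\sqrt{\log n})}$. From now on $x_k$ and $y_k$ refer to this solution.

Let $\omega=2^K/K$, let $\pi_k$ be the nearest-point map onto $[(k-1)\omega,k\omega]$, and define
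\[F_k=\{v\neq s:\ \pi_k(x_k(v))>\pi_k(y_k(v))\},\qquad F=\bigcup_kF_k .\]
Each vertex of $F_k$ violates its constraint at scale $k$, so $|F_k|\le\kappa'KB\,2^k$.

\begin{claim}\label{claim:fire}
If a path from $s$ to $v$ has no vertex in $F_k$, and $x_k(v)\ge k\omega$, then it has at least $2^k/K$ arcs.
\end{claim}
Indeed, $\pi_k(x_k(\cdot))$ rises by $\omega$ along the path, and by at most $2^{K-k}$ on each arc.

Taking $k=K$, we see that every path from $s$ to $S$ meets $F$, since $2^K/K>n$. It remains to protect $F$ in time. For $v\in F$, let $d(v)$ be the fewest arcs on a path from $s$ to $v$ whose interior avoids $F$. Let $k$ be the least index with $v\in F_k$. If $k\ge2$, then
\[x_{k-1}(v)\ge x_k(v)>(k-1)\omega\qquad\text{and}\qquad v\notin F_{k-1},\]
so Claim~\ref{claim:fire} gives $d(v)\ge2^{k-1}/K$. This bound is trivial for $k=1$. Thus, for every day $j\ge1$,
\[|\{v\in F:d(v)\le j\}|\le\sum_{k:\,2^k\le2Kj}|F_k|\le4\kappa'K^2B\,j.\]
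Protect the vertices of $F$ in increasing order of $d$, at the rate of $\ceil{4\kappa'K^2B}$ per day. Each $v\in F$ is protected by day $d(v)$. By induction on the day, no vertex of $F$ ever burns, and hence no vertex of $S$ does. The algorithm need not know $B$: it outputs the least rate at which this order succeeds.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:round}}\label{sec:proof}

We begin with the splitting lemma.

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Fix $z$. We first show that for $|a_1|,|a_2|\le r$ and $a=\min\{a_1,a_2\}$,
\begin{equation}\label{eq:key}
g^\delta_{zv}(a)\le g^{2r}_{zv}(a_1)+g^\delta_{zv}(a_2).
\end{equation}
This is clear if $a=a_2$. Otherwise $a_1<a_2\le a_1+2r$, and it suffices to check that
\[[y-a_1]_\delta\le[y-a_1]_{2r}+[y-a_2]_\delta\qquad\text{for every real }y.\]
For $y\le a_2$, the first term on the right is not truncated from above. For $y>a_2$, it is at least $a_2-a_1$. In both cases the inequality follows.

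(a) Taking $a=0$ in the definitions gives $C_z(z)\le0$. Let $a_1$ and $a_2$ attain $H_z(v)$ and $T_z(v)$, and let $a$ be the smaller of the two. Since $(1-\lambda)/\tau_H=\lambda/\tau_T=(1+\sigma)/\tau$, inequality \eqref{eq:key} gives
\[C_z(v)\ge a+(1+\sigma)\,g^\delta_{zv}(a)/\tau .\]
If $a\ge0$, the right side is at least $D(z,v)$. If $a<0$, then by smoothness it is at least
\[\sigma g^\delta_{zv}(a)/\tau\ge\sigma g^\delta_{zv}(0)/\tau\ge\sigma D(z,v).\]

(b) We treat both functions together. Let $(J,\delta',\tau')$ be $(H_z,2r,\tau_H)$ or $(T_z,\delta,\tau_T)$. In both cases
\[2r\le\delta'\le\delta\qquad\text{and}\qquad1+\sigma\le\tau/\tau'\le(1+\sigma)M.\]
For $v\in U_z$, let $a_v$ attain $J(v)$. We claim that
\begin{equation}\label{eq:interior}
-\sigma r/3\le a_v\le J(v)\le\sigma r/3 .
\end{equation}
The middle inequality is clear. Let $d\in[0,\gamma]$ attain $D(z,v)$, so that $g^\delta_{zv}(d)\le\tau\gamma$. Using $d$ in the definition of $J$ gives
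\[J(v)\le(1+\sigma)M\gamma\le\sigma r/3.\]
Now suppose $a_v<0$. By \eqref{eq:key} with $(a_1,a_2)=(a_v,d)$, and by smoothness,
\[g^{\delta'}_{zv}(a_v)\ge g^{2r}_{zv}(a_v)\ge g^\delta_{zv}(a_v)-g^\delta_{zv}(d)\ge\tau|a_v|-\tau\gamma .\]
Therefore
\[J(v)\ge a_v+(1+\sigma)\,g^{\delta'}_{zv}(a_v)/\tau\ge\sigma|a_v|-(1+\sigma)\gamma.\]
Comparing with the upper bound on $J(v)$, we get $|a_v|\le(1+\sigma)(M+1)\gamma/\sigma\le2M\gamma/\sigma\le\sigma r/3$. This proves \eqref{eq:interior}.

Take $u,v\in U_z$ and $-(1-\sigma)r\le a\le0$, and put $b=J(v)-J(u)+a$. By \eqref{eq:interior} we have $|a_u+b|\le r$, so $a_u+b$ is allowed in the definition of $J(v)$. By \eqref{eq:tri},
\[J(v)\le a_u+b+\frac{g^{\delta'}_{zu}(a_u)+g^{\delta'}_{uv}(b)}{\tau'}=J(u)+b+\frac{g^{\delta'}_{uv}(b)}{\tau'} .\]
That is, $a+g^{\delta'}_{uv}(b)/\tau'\ge0$. But $g^{\delta'}_{uv}(b)$, computed for $f$, equals $g^{\delta'}_{uv}(a)$ computed for $f+J$. This is the required smoothness.
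\end{proof}

Next we check that the recursion is well defined and stays close to its input.

\begin{lemma}\label{lem:inv}
The recursion has depth at most $h$. In every call, $f$ is $(\delta,\tau,r)$-smooth on $U$, and
\begin{equation}\label{eq:inv}
R\eta\le r\le2R\eta,\qquad 2RM\eta\le\bar\delta\le4RM\eta,\qquad 2r\le\sigma\bar\delta .
\end{equation}
In every call that does not stop, Lemma~\ref{lem:split} applies with $\gamma=4\eta/\sigma$, and
\begin{equation}\label{eq:near}
-\eta/2\le\mu(v)\le0\ \text{ for }v\in U,\qquad D(z,v)\le\eta/\sigma\ \text{ for }v\in W_z .
\end{equation}
\end{lemma}
\begin{proof}
A head call divides $\eta$ by $M$, a tail call divides $\tau$ by at least $M$, and neither parameter ever grows. So a chain of calls has at most $\ceil{3\sqrt{\log N}}$ head calls and $\ceil{2\sqrt{\log N}}$ tail calls. This bounds the depth.

The ratio $r/\eta$ is $2R$ in the initial call and in each head call, and a tail call multiplies it by $1-\sigma$. Since $(1-\sigma)^h\ge1/2$, the first part of \eqref{eq:inv} holds. The second part holds initially and is unaffected by tail calls. In a head call it follows from the first part for the parent. The third part follows from the first two, because $M\ge2/\sigma$.

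Smoothness holds initially. Suppose it holds in a call that does not stop. As $r\ge R\eta$, we have $4\eta/\sigma\le\sigma^2r/(6M)$, so Lemma~\ref{lem:split} applies. All shifts lie in $[0,\eta/2]$, and part (a) of that lemma gives the bounds on $\mu$. For $v\in W_z$,
\[\sigma D(z,v)\le C_z(v)\le\rho_z+\mu(v)+5w\le\eta .\]
Hence $W_z\subseteq U_z$. Part (b) now gives smoothness in both recursive calls, since $2R\eta/M\le(1-\sigma)r$.
\end{proof}

\begin{lemma}\label{lem:close}
Every call returns $x$ with $|x-f|\le\eta$ on $U$. In a call that does not stop,
\begin{equation}\label{eq:close}
|x_z-f-C_z|\le2w\ \text{ on }W_z,\qquad|x-f-\mu|\le2w\ \text{ on }U .
\end{equation}
\end{lemma}
\begin{proof}
We use induction, starting from the calls that stop. By \eqref{eq:psi}, $x_z$ is within $w$ of $(1-\lambda)x^H_z+\lambda x^T_z$. The latter is within $\eta/M+\lambda\eta\le w$ of $f+C_z$. This gives the first bound in \eqref{eq:close}. The second follows, because the pivot that attains $\mu(v)$ has $v\in W_z$. Finally, $|x-f|\le\eta/2+2w\le\eta$.
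\end{proof}

Two more lemmas describe the random choices in a single call. The first is the usual property of geometric shifts, and its proof is in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:overlap}
For each $u\in U$, the expected number of pivots $z$ with $u\in W_z$ is at most $e^{3\sigma}$.
\end{lemma}

\begin{lemma}\label{lem:stair}
Let $e=(u,v)$ have both ends in $W_z$. Fix $x^H_z$ and $x^T_z$, and let $\alpha$ and $\beta$ be their excesses on $e$. Over the choice of $k_z$,
\[\E\exc_{x_z}(e)\le\alpha+\lambda\beta,\qquad\Pr[\exc_{x_z}(e)>0]\le\mathbf 1_{\alpha>0}+2\lambda\,\mathbf 1_{\beta>0}+\lambda\beta/w .\]
\end{lemma}
\begin{proof}
Let $\Phi(a,b)=a+\psi(b-a+k_zw)-\lambda k_zw$. The slope of $\psi$ lies in $[0,1]$, so $\Phi$ is nondecreasing in each argument. Also $\Phi(a+y,b+y)=\Phi(a,b)+y$. With $\ell=\ell_e+N^{-2}$, we get
\[x_z(v)\le\Phi\big(x^H_z(u)+\ell+\alpha,\ x^T_z(u)+\ell+\alpha+\beta\big)=\Phi\big(x^H_z(u),\,x^T_z(u)+\beta\big)+\ell+\alpha .\]
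Writing $y=x^T_z(u)-x^H_z(u)$, this says that
\[\exc_{x_z}(e)\le\alpha+\psi(y+k_zw+\beta)-\psi(y+k_zw).\]
As $k_z$ runs over its $M$ values, the intervals on which $\psi(\cdot+k_zw)$ has slope $1$ tile the real line. So the increment of $\psi$ above has mean $\lambda\beta$. It is zero if $\beta=0$. Otherwise it is positive for at most $2+\beta/w$ values of $k_z$.
\end{proof}

We are ready for the main induction. Let $A=16RMP$.

\begin{lemma}\label{lem:main}
Consider a call at depth $h-d$, and an arc $e=(u,v)$ with both ends in $U$. Let $q=\bar\delta p_e/\tau$ and $\xi=\max\{q,\ \Delta_ef-\ell_e\}$. Given the input of the call, its output satisfies
\[\text{\rm(i)}\ \ \E\exc_x(e)\le e^{6\sigma d}\,\xi,\qquad\qquad\text{\rm(ii)}\ \ \Pr[\exc_x(e)>0]\le10^dA\,p_e/\tau .\]
\end{lemma}
\begin{proof}
If $q>w/4$, then \eqref{eq:inv} gives $p_e/\tau>w/(4\bar\delta)\ge1/A$, and (ii) is trivial. So in proving (ii) we may assume $q\le w/4$.

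\emph{Calls that stop.} Here $x=f$, and (i) is immediate. For (ii), Lemma~\ref{lem:arc} gives $\Delta_ef-\ell_e\le q$. The excess is therefore zero if $p_e=0$ or $\eta\le N^{-2}$. In the remaining case $\tau\le N^{-2}\le p_e$, and the bound in (ii) is at least $1$.

\emph{Easy arcs.} Now suppose that the call does not stop, so $d\ge1$. If $\Delta_ef\le\ell_e-2\eta$, then $x$ satisfies $e$ by Lemma~\ref{lem:close}. If $\xi\ge\eta/\sigma$, then $\exc_x(e)\le\xi+2\eta\le(1+2\sigma)\xi$, which gives (i). Thus, for both (i) and (ii), we may assume
\[\ell_e-\Delta_ef<2\eta\qquad\text{and}\qquad q\le\eta/\sigma .\]

\emph{Bounds for one pivot.} By \eqref{eq:arc}, $g^\delta_{uv}(2\eta)\le\bar\delta p_e$, so $D(u,v)\le2\eta+q$. Let $z$ be a pivot with $u\in W_z$. By \eqref{eq:near} and the triangle inequality,
\[D(z,v)\le2\eta/\sigma+2\eta\le\gamma.\]
So $u$ and $v$ both lie in $U_z$, even if $v\notin W_z$. Put
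\[q_H=\frac{2r\,p_e}{\tau_H}\le2\sigma q,\qquad q_T=\frac{\bar\delta p_e}{\tau_T}=(1+\sigma)Mq,\qquad Q=q_H+\lambda q_T\le e^{3\sigma}q .\]
Both $q_H$ and $q_T$ are at most $2M\eta/\sigma<(1-\sigma)r$. Lemmas~\ref{lem:split}(b) and~\ref{lem:arc}, applied on $U_z$, give
\begin{equation}\label{eq:children}
\Delta_e(f+H_z)-\ell_e\le q_H,\qquad\Delta_e(f+T_z)-\ell_e\le q_T,\qquad\Delta_e(f+C_z)-\ell_e\le Q .
\end{equation}
In particular, if $v\in W_z$, the quantity $\xi$ equals $q_H$ in the head call and $q_T$ in the tail call.

\emph{Gluing.} For each $z$ with $u\in W_z$, define
\[E_z=\begin{cases}\exc_{x_z}(e)&\text{if }v\in W_z,\\ \max\{0,\,Q-w\}&\text{if }v\notin W_z.\end{cases}\]
We claim that $\exc_x(e)\le\sum_{z:\,u\in W_z}E_z$. Let $z$ attain the minimum that defines $x(u)$. If $v\in W_z$, then $\Delta_ex\le\Delta_ex_z$, as needed. If $v\notin W_z$, then \eqref{eq:close} and the definition of $W_z$ give
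\begin{align*}
x(v)&\le f(v)+\mu(v)+2w<f(v)+C_z(v)-\rho_z-3w,\\
x(u)&\ge f(u)+C_z(u)-\rho_z-2w .
\end{align*}
So $\Delta_ex<\Delta_e(f+C_z)-w\le\ell_e+Q-w$ by \eqref{eq:children}. The claim follows.

\emph{Proof of} (i). Condition on the shifts, which fixes the clusters. If $v\in W_z$, then Lemma~\ref{lem:stair} and the induction hypothesis give
\[\E E_z\le e^{6\sigma(d-1)}(q_H+\lambda q_T)=e^{6\sigma(d-1)}Q.\]
The same bound is trivial if $v\notin W_z$. Summing over $z$ and using Lemma~\ref{lem:overlap},
\[\E\exc_x(e)\le e^{3\sigma}\cdot e^{6\sigma(d-1)}\cdot e^{3\sigma}q\le e^{6\sigma d}\xi .\]

\emph{Proof of} (ii). Here $Q\le2q\le w$, so $E_z=0$ if $v\notin W_z$. Suppose $v\in W_z$, and again condition on the shifts. Apply Lemma~\ref{lem:stair}, then (ii) for both recursive calls and (i) for the tail call. With $A'=10^{d-1}A$, this gives
\[\Pr[E_z>0]\le A'\frac{p_e}{\tau_H}+2\lambda A'\frac{p_e}{\tau_T}+\frac{2\lambda q_T}{w}\le\Big(2A'+4A'+\frac{4\bar\delta}{w}\Big)\frac{p_e}{\tau}\le7A'\,\frac{p_e}{\tau}.\]
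The last step uses $4\bar\delta/w\le16RMP=A$. A union bound over $z$ and Lemma~\ref{lem:overlap} finish the proof, since $7e^{3\sigma}\le10$.
\end{proof}

Finally, consider the initial call. Property R1 follows from Lemma~\ref{lem:close}, because $\eta_0\le\eps N$. In this call $\tau=1$ and $q=Np_e$. Moreover $\Delta_ef-\ell_e=\E[X_v-X_u-\ell_e]\le Np_e$, so $\xi=Np_e$. Lemma~\ref{lem:main} with $d=h$ gives R3, and it gives R2 with
\[\kappa=10^hA=2^{O(\sqrt{\log N})}\eps^{-O(1)}.\]
The running time is bounded in Appendix~\ref{app:time}. This completes the proof of Theorem~\ref{thm:round}.\qed

\appendix
\section*{APPENDIX}

\section{Running Time}\label{app:time}

By Lemma~\ref{lem:overlap}, the expected total size of the domains at depth $d$ is at most $(2e^{3\sigma})^dn$. Since $d\le h=O(\sqrt{\log N})$, the expected number of calls is polynomial. Within a call, each $H_z(v)$ and $T_z(v)$ is the minimum of a piecewise linear function with $O(N)$ breakpoints, so it can be computed exactly.

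We may take $\eps$ rational, and then all parameters are rational and of polynomial length. The new values in a call are obtained from the old ones by sums, comparisons, and multiplication by parameters or by probabilities of the local solution. So a common denominator grows by a factor of polynomial length at each level, and all numbers keep polynomial length.

\section{Omitted Proofs from Section~\ref{sec:analysis}}\label{app:omitted}

\subsection{Proof of Lemma~\ref{lem:price}}
The client pays at most $\dist_{G-F}(s,t)$ in total, and at least $\dist_G(s,t)$ of this is length. This proves the upper bound.

Put the same toll $y$ on all arcs of $F$, and let $\phi(y)$ be the client's total payment. Then $\phi(y)=\min_{0\le j\le n}(a_j+jy)$, where $a_j$ is the least length of an $s$-$t$ path with at most $j$ arcs of $F$. The $a_j$ are found by dynamic programming. The function $\phi$ is concave, has integer slopes, and rises by $\Gamma(F)$ on $[0,\infty)$.

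Let $y_j$ be the largest toll at which the left slope is at least $j$, or $0$ if there is none. Then $\Gamma(F)=\sum_{j=1}^ny_j$. Since ties favor the leader, toll $y_j$ collects at least $jy_j$. So the best of these tolls collects at least $\Gamma(F)/\sum_{j=1}^n(1/j)$.\qed

\subsection{Proof of Lemma~\ref{lem:overlap}}
We may assume $|U|\ge2$. For $z\in U$, let
\[\Theta_z=\frac1{5w}\Big(C_z(u)-\min_{z'\ne z}\big(C_{z'}(u)-\rho_{z'}\big)\Big),\]
which is independent of $G_z$. If $u\in W_z$, then $G_z\ge\Theta_z-1$. For every integer $k$ we have $\Pr[G_z\ge k]\le(1+\sigma)^2\Pr[G_z\ge k+2]$. Therefore
\[\Pr[u\in W_z]\le(1+\sigma)^2\Pr[G_z>\Theta_z]\le(1+\sigma)^2\Big(\Pr\big[\min\{G_z,k_0\}>\Theta_z\big]+\Pr[G_z>k_0]\Big).\]
The event $\min\{G_z,k_0\}>\Theta_z$ says that $z$ is the only pivot attaining $\mu(u)$. These events are disjoint for different $z$. Also $\Pr[G_z>k_0]\le(1+\sigma)^{-k_0}\le\sigma/N$. Summing over $z$ gives at most $(1+\sigma)^3\le e^{3\sigma}$.\qed

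\section{Variants and Special Cases}\label{app:special}

\paragraph{Undirected and vertex interdiction.}
Replace an undirected edge by two opposite arcs with its length and cost. Since lengths are nonnegative, a potential violates at most one of the two, so the optimum does not change. To delete vertices, split each vertex into two, joined by an arc of length $0$ that carries its cost, and make all other arcs undeletable. Thus the interdiction part of Theorem~\ref{thm:main} covers these variants.

\medskip\noindent
The next three problems are instances of {\sc DiffDel}. With polynomially bounded integer lengths, Theorem~\ref{thm:diff} gives a $2^{O(\sqrt{\log n})}$-approximation for each.

\paragraph{Minimum toll booth.}
We are given an acyclic $s$-$t$ flow and the latency $\ell_e$ of each arc under this flow. We want nonnegative tolls on as few arcs as possible so that all paths in the support of the flow become shortest paths. Give each arc $e=(u,v)$ the constraint $x(v)-x(u)\le\ell_e$ at cost $1$. For each arc that carries flow, add the undeletable constraint $x(u)-x(v)\le-\ell_e$. A potential $x$ yields the valid tolls $\max\{0,\Delta_ex-\ell_e\}$. Conversely, valid tolls yield a potential, namely the distance from $s$, that violates only tolled arcs.

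\paragraph{Length-bounded cut.}
To delete arcs so that every $s$-$t$ path has length at least $L$, add an undeletable arc $(t,s)$ of length $-L$.

\paragraph{Discrete time-cost tradeoff.}
Give each job a start variable and a finish variable. Precedences and the deadline are undeletable constraints. Suppose a job can be run in times $d_1<\dots<d_k$ at costs $b_1>\dots>b_k$. Require its duration to be at least $d_1$. For each $i<k$, add a constraint of cost $b_i-b_{i+1}$ that its duration is at least $d_{i+1}$. The violated constraints cost exactly what the job costs beyond $b_k$.

\end{document}
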